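\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{innercustomthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newenvironment{customthm}[1]
 {\renewcommand\theinnercustomthm{#1}\innercustomthm}
 {\endinnercustomthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\crs}{\mathrm{cr}}

\begin{document}
\title[Curves intersecting once on average]{Curves intersecting once on average and their crossing numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least total number of intersections among $m$ distinct simple closed curves on the closed orientable surface of genus $g$ is asymptotic to $m^2\log^2(m/g)/(4\pi^2g)$, provided that $m$ is superlinear and subexponential in $g$. In particular, the largest system of curves intersecting at most once on average has size $\exp((\pi+o(1))\sqrt{2g})$. We also find the asymptotic crossing number on a surface of large genus of every dense graph, including the complete graph. The lower bounds come from encoding a curve system by integer partitions, and the matching constructions come from random geodesic segments on hyperbolic surfaces.
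\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Write $S_g$ for the closed orientable surface of genus $g$. A \emph{curve system} on $S_g$ is a finite set of isotopy classes of essential simple closed curves. How large can a curve system be if its curves intersect only a little? If they are disjoint the answer is $3g-3$. If they pairwise intersect exactly once it is $2g+1$, by Malestein-Rivin-Theran \cite{mrt}, and Aougab-Gaster \cite{ag1} showed that there are many inequivalent extremal systems. For \emph{$1$-systems}, whose curves pairwise intersect at most once, work of Przytycki \cite{przytycki}, Greene \cite{greene} and Aougab-Gaster \cite{ag2} has established that the answer is of order $g^2$. The problem of an asymptotically precise count, raised in \cite{ag1}, remains open.

In this paper we give an asymptotically precise answer when the intersection numbers are bounded on average. The \emph{crossing number} of a curve system is the sum of the geometric intersection numbers of its unordered pairs of curves. Let $\Cr(g,m)$ be the least crossing number of a system of $m$ curves on $S_g$. All logarithms are natural. We show:

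\begin{customthm}{1}
\label{MainThm}
If $m/g\to\infty$ and $\log m=o(g)$, then
$$\Cr(g,m)=\left(\frac1{4\pi^2}+o(1)\right)\frac{m^2}{g}\,\log^2\frac mg .$$
\end{customthm}

A lower bound of this order is due to Hubard-Parlier \cite{hp}. For $m=g^{1+\alpha}$, Baader-J\"org-Parlier \cite{bjp} determined $\Cr(g,m)$ up to absolute constants, and Baik \cite{baik} optimized the constant in their construction. Theorem \ref{MainThm} closes the remaining gap: in that range the crossing number is asymptotic to $\frac{\alpha^2}{4\pi^2}\,g^{1+2\alpha}\log^2g$.

Let $M(g,k)$ be the largest size of a curve system on $S_g$ in which the average intersection number of a pair is at most $k$. Baader-J\"org-Kosanovi\'c \cite{bjk} showed that $\log M(g,1)$ is of order $\sqrt g$. As a consequence of our results we find the growth rate:

\begin{corollary*}
If $gk\to\infty$ and $k/g\to0$, then $M(g,k)=g\exp\big((\pi+o(1))\sqrt{2gk}\big)$. In particular, $M(g,1)=\exp\big((\pi+o(1))\sqrt{2g}\big)$.
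\end{corollary*}

The same methods apply to drawings of graphs. Let $\crs_g(G)$ be the least number of crossings in a drawing of a simple graph $G$ on $S_g$. This invariant was studied by Shahrokhi-S\'ykora-Sz\'ekely-Vr\v{t}o \cite{sssv}, and its order of magnitude for dense graphs was found by Hubard-de Mesmay-Parlier \cite{hmp}. It turns out that, to leading order, it does not depend on the structure of a dense graph at all:

\begin{customthm}{2}
\label{GraphThm}
Fix $\rho>0$, let $G$ be a graph with $n$ vertices and $m\ge\rho n^2$ edges, and let $\lambda=\min\{g,n^2/g\}$. As $\lambda\to\infty$,
$$\crs_g(G)=\left(\frac1{4\pi^2}+o(1)\right)\frac{m^2}{g}\,\log^2\lambda .$$
In particular, $\crs_g(K_n)\sim n^4\log^2\lambda/(16\pi^2g)$ and $\crs_g(K_{n,n})\sim n^4\log^2\lambda/(4\pi^2g)$.
\end{customthm}

The hypothesis says only that $g\to\infty$ and $g=o(n^2)$. Recall that $K_n$ embeds once $g$ is about $n^2/12$.

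Both lower bounds follow from a single inequality, which holds in every genus:

\begin{customthm}{3}
\label{LowerThm}
There is an absolute constant $C$ with the following property. Let $g\ge1$, and let $\Gamma$ be either a realization of a system of $m$ curves on $S_g$, in which case set $n=0$, or the set of $m$ edges of a drawing on $S_g$ of a simple graph with at most $n$ vertices. Let $X$ be the number of crossings of $\Gamma$, let $\nu=4g+3n$, and suppose that $s=m/\nu\ge3$. Then
$$\sqrt X\ \ge\ \frac{m}{\pi\sqrt{\nu}}\,\big(\log s-\log\log s-C\big).$$
\end{customthm}

For graphs with $n=o(g)$ this is a crossing lemma whose constant is optimal, by Theorem \ref{GraphThm}.

The constant $1/4\pi^2$ arises in two different ways. To prove Theorem \ref{LowerThm}, we push the curves onto a trivalent spine and record, along each oriented edge, which strands turn left and which turn right. The record is a Young diagram whose boxes are crossings, and so the Hardy-Ramanujan growth rate of the partition function limits the number of subsystems. This accounts for a factor $\zeta(2)=\pi^2/6$. In the constructions, the constant comes from the Crofton and Gauss-Bonnet formulas. Thus hyperbolic geodesics are an asymptotically optimal way to route curves through a surface.

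Several of the ingredients have earlier forms. The encoding of periodic words by shuffles underlies the bijection of Gessel-Reutenauer \cite{gr} and the description of Lorenz links by Young diagrams \cite{bw, dehornoy}. Bounds for the number of curves with few self-intersections, also obtained on a spine, appear in work of Parlier \cite{parlier}. Drawings by random or short geodesics go back to Moon \cite{moon} and Pach-T\'oth \cite{pt}, and are used on hyperbolic surfaces in \cite{hmp}. Building many curves by chaining subsurfaces into a necklace is the method of \cite{bjk}.

Our results concern averages, and they do not determine the asymptotic size of a largest $1$-system. They also leave open the range in which $m$ is exponential in $g$, where our construction runs out of room:

\begin{question}
For fixed $c>0$ and $m=\lfloor e^{cg}\rfloor$, what is the asymptotic value of $\Cr(g,m)/(gm^2)$?
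\end{question}

\textbf{Organization of paper.} In \S\ref{background} we fix conventions and recall two classical facts. In \S\ref{spine section} we push a system onto a spine with controlled multiplicities, and in \S\ref{partition section} we prove Theorem \ref{LowerThm}. In \S\ref{hyperbolic section} we draw a graph on a hyperbolic surface, and in \S\ref{network section} we join copies of that surface into networks. These are used to prove Theorem \ref{MainThm} and its corollary in \S\ref{curves section}, and Theorem \ref{GraphThm} in \S\ref{graphs section}.

\section{Background}
\label{background}

A \emph{realization} of a curve system is a choice of embedded representatives meeting only in transverse double points, called \emph{crossings}. The least number of crossings in a realization is the crossing number of the system; see \cite[Ch.~1]{fm} for this and other standard facts on curves. In a \emph{drawing} of a graph, the edges are embedded arcs whose interiors avoid the vertices and meet only in transverse double points. A self-crossing edge can be shortened to an embedded one without creating crossings. In a drawing with the least number of crossings, two edges with a common vertex do not cross, since otherwise one could exchange their initial segments.

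We write $\Ent(Z)$ for the Shannon entropy of a discrete random variable $Z$. Entropy is subadditive, does not increase when a function is applied, and is at most the logarithm of the number of possible values. We write $|\kappa|$ for the sum of the parts of an integer partition $\kappa$, which may be empty. The following is the elementary half of the Hardy-Ramanujan estimate:

\begin{lemma}
\label{partition entropy}
For every random partition $\kappa$ with finitely many values and every $\beta>0$, we have $\Ent(\kappa)\le\beta\,\E|\kappa|+\pi^2/(6\beta)$.
\end{lemma}

\begin{proof}
By concavity of the logarithm, $\Ent(\kappa)-\beta\,\E|\kappa|\le\log\sum_\mu e^{-\beta|\mu|}$, where the sum is over all partitions. The right side is
$$-\sum_{j\ge1}\log(1-e^{-\beta j})=\sum_{k\ge1}\frac1{k(e^{\beta k}-1)}\le\sum_{k\ge1}\frac1{\beta k^2}.\qedhere$$
\end{proof}

We will also use the \emph{Crofton formula} (see \cite{santalo}) in the following form. On a closed hyperbolic surface of area $A$, fix a geodesic segment of length $a$, and choose a geodesic segment of length $b$ whose initial vector is uniform in the unit tangent bundle. Then the expected number of intersections of the two segments is
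\begin{equation}
\label{crofton}
\frac{ab}{2\pi A}\int_0^{2\pi}|\sin\theta|\,d\theta=\frac{2ab}{\pi A}.
\end{equation}

\section{Pushing a system onto a spine}
\label{spine section}

Let $\Sigma$ be a compact connected oriented surface with non-empty boundary. By a \emph{spine} we mean a graph $B\subset\Sigma$ onto which $\Sigma$ deformation retracts, whose vertices have valence one or three, with at least one of valence three, and which meets $\partial\Sigma$ exactly in its \emph{leaves}, the vertices of valence one.

A \emph{system on $(\Sigma,B)$} is a finite collection of homotopically non-trivial embedded closed curves and embedded arcs joining distinct leaves, whose interiors meet only in transverse double points. We require that no two are homotopic, as unoriented curves and relative to endpoints. Each element is homotopic to a unique edge path in $B$ without backtracking, and the closed paths among these are not proper powers. The \emph{load} of the system is the largest number of times that these paths together traverse one edge.

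Our encoding will need the number of strands on each edge, and so we need a spine on which the load is moderate. We obtain one by puncturing the surface a few times.

\begin{lemma}
\label{spine lemma}
Let $\Gamma,g,m,n,X$ be as in Theorem \ref{LowerThm}, and let $T\ge2$ be an integer. There is a system of $m$ curves or arcs with $X$ crossings on some $(\Sigma,B)$, whose load is at most $3T^2$, so that the number of trivalent vertices of $B$ is at most
$$4g+3n+\frac{10(X+m)}{T}.$$
\end{lemma}

\begin{proof}
In the case of a graph, first discard isolated vertices. Split each other vertex, of degree $d$ say, into $\lceil d/T\rceil$ nearby vertices of degree at most $T$, by grouping consecutive edges. This creates no crossings, and gives a simple graph with $n'\le n+2m/T$ vertices. In the case of curves, set $n'=0$.

We turn the union of $\Gamma$ into a graph $H\subset S_g$ of valence at most three. Replace each crossing by a short edge with two trivalent ends. At each of the $n'$ vertices, merge the incident edges through a small planar binary tree ending in a leaf at that vertex. Finally, cut each complementary region into a single disk by adding arcs with distinct endpoints in the interiors of edges. Then $H$ is connected, and it has a thickening $N$ that contains $\Gamma$ and has the $n'$ leaves on its boundary. Within $N$, the elements of $\Gamma$ are homotopic to edge paths that together traverse each edge at most $T$ times. The union of $\Gamma$ has at most $2X+m$ edges, so the number $F$ of faces of $H$ is at most $2X+m+1$.

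Choose a spanning tree $\mathcal T$ of the dual graph of $H$. There is a non-empty set of at most $1+F/T$ vertices of $\mathcal T$ whose removal leaves components with at most $T$ vertices each. To find it, hang $\mathcal T$ from a vertex, which we select, and repeatedly select a lowest vertex whose subtree has more than $T$ vertices, discarding that subtree. Add to this set the faces into which the leaves point, and call the result $\mathcal R$. Let $\Sigma$ be the union of $N$ with the faces not in $\mathcal R$, so that $\chi(\Sigma)=2-2g-|\mathcal R|$.

For each component $U$ of $\mathcal T\setminus\mathcal R$, choose one edge of $\mathcal T$ joining it to $\mathcal R$. Delete from $H$ the edges dual to this edge and to the edges of $U$; there are at most $T$ of them. Collapsing the faces of each $U$ in turn, starting from the chosen edge, deformation retracts $\Sigma$ onto the remaining graph $H'$. A deleted edge is pushed onto the rest of the boundary of the disk formed by the faces of $U$ lying beyond it. That path runs only along sides of edges of $H'$ that face $U$, and along each such side at most once. Since an edge has two sides, the resulting paths traverse each edge of $H'$ at most $T+2T^2\le3T^2$ times.

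Remove backtracking from the paths, prune $H'$ until only the $n'$ original leaves remain, and erase bivalent vertices. This gives a spine $B$. Curves that are essential and distinct in $S_g$ are so in $\Sigma$, and distinct arcs have distinct pairs of endpoints, so we have a system on $(\Sigma,B)$. The number of trivalent vertices of $B$ is $n'-2\chi(\Sigma)>0$, and
$$n'-2\chi(\Sigma)\le4g+3n'+\frac{2F}T\le4g+3n+\frac{8m+4X+2}{T}.\qedhere$$
\end{proof}

\section{Encoding a system by partitions}
\label{partition section}

The heart of the lower bound is the following inequality.

\begin{proposition}
\label{key}
Suppose that $B$ has $V$ trivalent vertices, and that a system of $m$ curves and arcs on $(\Sigma,B)$ has $X$ crossings and load at most $W$. Then, for every $p\in(0,1)$,
$$m\log\frac1p\ \le\ \pi\sqrt{VX}+\frac{3V\log(W+1)}{p}.$$
\end{proposition}

Let $\Omega$ be the set of edge paths of the system, taken with both orientations. No non-trivial element of a free group is conjugate to its inverse, so $|\Omega|=2m$. At each trivalent vertex it visits, a path turns either left (L) or right (R).

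A \emph{strand} over an oriented edge $e$ is an occurrence of $e$ in a path of $\Omega$. There are at most $W$ strands over $e$. The \emph{past} of a strand is the sequence of its turns before $e$, most recent first, and its \emph{future} is the sequence of its turns after $e$. These sequences are periodic for closed curves and finite for arcs. Since the turns determine the path, no past over $e$ is a proper prefix of another, and likewise for futures.

Order the strands over $e$ lexicographically by their pasts, with $\mathrm L<\mathrm R$, and break ties lexicographically by their futures. This is a linear order, because the paths are distinct and none is a proper power. From the definition we have:
\begin{itemize}
\item[$(\ast)$] If $e$ starts at a trivalent vertex, then the strands that turned left onto $e$ precede those that turned right onto $e$. Each of the two groups keeps the order it had over the previous edge.
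\end{itemize}

Call an oriented edge a \emph{fork} if it ends at a trivalent vertex, so that there are $3V$ forks. For a subset $\Omega'\subset\Omega$ and a fork $e$, let $w_e(\Omega')$ be the word in L and R listing the next turns of the strands of $\Omega'$ over $e$, in order.

\begin{lemma}
\label{decode}
The words $w_e(\Omega')$ determine $\Omega'$.
\end{lemma}

\begin{proof}
By $(\ast)$, the strand at the $j$th letter L of $w_e(\Omega')$ continues as the $j$th strand of $\Omega'$ over the edge leaving $e$ to the left. The strand at the $j$th letter R from the end continues as the $j$th strand from the end over the edge leaving to the right. Thus each strand can be followed until it closes up or reaches a leaf. Every closed path contains a fork and every arc begins with one, so this recovers all paths of $\Omega'$.
\end{proof}

An \emph{inversion} of a word is a pair of positions with R in the earlier one and L in the later one.

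\begin{lemma}
\label{inversions}
The words $w_e(\Omega)$ have at most $2X$ inversions in total. The two strands of an inversion belong to different elements of $\Omega$.
\end{lemma}

\begin{proof}
Suppose that strands $\sigma<\tau$ over $e$ form an inversion, so that $\sigma$ turns right and $\tau$ turns left. Their pasts differ, for otherwise the tie would have been broken the other way. Lift both paths to the planar tree $\widetilde B\subset\widetilde\Sigma$ through the same lift of $e$. The lifts meet in a segment whose last edge is this lift of $e$. The lift of $\sigma$ enters the segment by a left turn, that is, from the left, and leaves it to the right. The lift of $\tau$ does the opposite.

Compactify $\widetilde\Sigma$ to a disk by adding its ends. The endpoints of the two lifts are then four distinct points of the boundary circle, and the two pairs are linked. So the corresponding lifts of elements of the system cross. As the elements are embedded, these are lifts of different elements.

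Each crossing on $\Sigma$ determines just one $\pi_1\Sigma$-orbit of unordered pairs of unoriented lifts, so at most $X$ such orbits arise. An orbit gives at most two inversions, one for each orientation of the common segment.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Form $\Omega'$ by including each of the $2m$ elements of $\Omega$ independently with probability $p$. In particular, the two orientations of a curve are chosen independently. Then $\Ent(\Omega')\ge2mp\log(1/p)$.

For a fork $e$, count the letters R preceding each letter L in $w_e(\Omega')$. The non-zero counts are the parts of a partition $\kappa_e$, and $|\kappa_e|$ is the number of inversions of the word. The word is determined by $\kappa_e$ together with the numbers of letters L and R, which lie in $\{0,\ldots,W\}$. By Lemma \ref{inversions}, each inversion for $\Omega$ survives in $\Omega'$ with probability $p^2$, and $\sum_e\E|\kappa_e|\le2p^2X$. Lemmas \ref{decode} and \ref{partition entropy} now give, for every $\beta>0$,
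\begin{align*}
2mp\log\frac1p&\le\sum_e\big(2\log(W+1)+\Ent(\kappa_e)\big)\\
&\le6V\log(W+1)+2\beta p^2X+\frac{\pi^2V}{2\beta}.
\end{align*}
The infimum over $\beta$ of the sum of the last two terms is $2\pi p\sqrt{VX}$. Dividing by $2p$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LowerThm}]
We may assume that $X\le\nu s^2\log^2s$, since otherwise $\sqrt X>m\log s/\sqrt\nu$. Apply Lemma \ref{spine lemma} with $T=\lceil s^3\rceil$. With absolute implied constants, we obtain
$$V\le\nu\left(1+O\Big(\frac{\log^2s}s\Big)\right)\quad\text{and}\quad\log(W+1)=O(\log s).$$
Take $p=(\log s)/s$ in Proposition \ref{key}. The last term there is $O(\nu s)=O(m)$, so
$$\pi\sqrt{VX}\ge m\big(\log s-\log\log s-O(1)\big).$$
Since $(\log^3 s)/s$ is bounded, replacing $V$ by $\nu$ changes only the $O(1)$ term.
\end{proof}

\section{A graph on a hyperbolic surface}
\label{hyperbolic section}

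We turn to constructions. All of them are assembled from copies of one drawing. For a drawing $D$ of a graph with $m_0$ edges and $X_0$ crossings, set
$$\iota(D)=\frac1{m_0^2}\Big(2X_0+\sum_v\deg(v)^2\Big).$$
This is the expected number of crossings and common endpoints of two independent uniformly chosen edges.

\begin{proposition}
\label{block}
For each $\epsilon>0$ there is an $h$, and a drawing $D$ on $S_h$ of a simple bipartite graph with at most $\epsilon h$ vertices and minimum degree $\delta\ge2$, so that
$$\iota(D)\le(1+\epsilon)\,\frac{\log^2\delta}{2\pi^2h}.$$
\end{proposition}

\begin{proof}
Let $\ell\to\infty$. Since surface groups are residually finite, there is a closed orientable hyperbolic surface $Y$ with injectivity radius greater than $\ell$. Let $h$ be its genus and $A=4\pi(h-1)$ its area. Every disk of radius $\ell$ is embedded, and covers the fraction $q=2\pi(\cosh\ell-1)/A$ of $Y$. In particular $h/\ell\to\infty$.

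Choose $N=\lfloor h/\ell\rfloor$ red points and $N$ blue points in $Y$, independently and uniformly. Join a red point to a blue point by the shortest geodesic whenever their distance is at most $\ell$. Almost surely this is a drawing, in which edges with a common vertex do not cross. The expected degree of a vertex is $d=Nq\sim e^\ell/(4\ell)$, and the expected number of edges is $\mu=Nd$.

Conditioned on being present, an edge has uniform initial vector, independent of its length. Edges on disjoint pairs of points are independent, so by \eqref{crofton} we have $\E(2X_0)\le\mu^2\cdot2\ell^2/(\pi A)$. The degrees are binomial, so
$$\E\sum_v\deg(v)^2\le2N(d^2+d)=O(\mu^2\ell/h).$$
Thus $Q=2X_0+\sum_v\deg(v)^2$ satisfies
$$\E Q\le(1+o(1))\,\frac{\mu^2\ell^2}{2\pi^2h}.$$
By Markov's inequality, $Q\le(1+1/\ell)\E Q$ with probability at least $1/(\ell+1)$. The events that the various edges are present are pairwise independent. So by Chebyshev's inequality, the probability of having fewer than $(1-1/\ell)\mu$ edges is at most $\ell^2/\mu$, which is smaller than $1/(\ell+1)$ for large $\ell$. Fix an outcome with $Q\le(1+1/\ell)\E Q$ and at least $(1-1/\ell)\mu$ edges.

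Now delete vertices of degree less than $d/\ell$, one at a time, for as long as there are any. This removes at most $2\mu/\ell$ edges and does not increase $Q$. What remains has $(1-o(1))\mu$ edges or more, at most $2h/\ell$ vertices, and minimum degree $\delta\ge d/\ell$. As $\log\delta\ge(1-o(1))\ell$, it has the required properties when $\ell$ is large.
\end{proof}

\section{Networks}
\label{network section}

For the rest of the paper we fix $0<\epsilon<1/4$, and a drawing $D$ on $Y=S_h$ given by Proposition \ref{block}. We write $\iota=\iota(D)$. The quantities $h,\delta,\iota$ are now constants, and other parameters will tend to infinity before $\epsilon$ tends to $0$. Constants implied by $O(\epsilon)$ are absolute; the others may depend on $\epsilon$ and $D$.

Let $U_t$ be the set of red vertices of $D$ for $t$ even, and the set of blue vertices for $t$ odd. Given $K\ge1$, a \emph{walk} is a sequence $\omega=(v_0,\ldots,v_K)$ of successively adjacent vertices with $v_t\in U_t$. Let $P$ be the law of the walk in which $v_0$ is chosen with probability proportional to its degree, and each later vertex is a uniform neighbor of the previous one. Under $P$, each edge $v_{t-1}v_t$ is uniform among the edges of $D$, and
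\begin{equation}
\label{small atoms}
P(\omega)\le\delta^{-K}\quad\text{for every walk }\omega.
\end{equation}

Given an integer $R\ge1$ and functions $a_t:U_t\to\Z/R\Z$ for $0\le t\le K$, we build a surface, called a \emph{network}. For each $r\in\Z/R\Z$, take copies $Y_{1,r},\ldots,Y_{K,r}$ of $Y$, and a sphere $Z_r$, which we call a \emph{hub}. Set $Y_{0,r}=Y_{K+1,r}=Z_r$. For each $0\le t\le K$, each $v\in U_t$ and each $r$, attach a tube from $Y_{t,r}$ to $Y_{t+1,\,r+a_t(v)}$, respecting orientations. On a copy of $Y$ the tube is attached in place of a small disk about $v$, and on a hub it is attached anywhere. Each vertex of each copy of $D$ receives exactly one tube. A tube adds at most one to the genus, so the genera of the components of the network sum to at most
\begin{equation}
\label{genus}
\gamma:=(1+\epsilon)(K+1)Rh.
\end{equation}

A \emph{pass} is a pair $(r,\omega)$ of an index $r\in\Z/R\Z$ and a walk. It describes an embedded arc in the network. The arc leaves $Z_r$ by the tube for $v_0$, follows the edge $v_0v_1$ in the copy of $Y$ it reaches, takes the tube for $v_1$, and so on. It ends on the hub $Z_{r+a(\omega)}$, where
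$$a(\omega)=\sum_{t=0}^Ka_t(v_t).$$
The \emph{cost} of a pair of passes is the sum of three numbers:
\begin{enumerate}[(i)]
\item the number of crossings between edges that they follow in the same copy of $Y$;
\item the number of tubes that they both use;
\item the number of pairs of ends, one from each pass, lying on the same hub.
\end{enumerate}

Any finite family of passes can be drawn so that the cost bounds the crossings of each pair. On a copy of $Y$, draw passes following the same edge in parallel. A tube or a hub can be cut open to a disk, avoiding the finitely many points where arcs enter it, and we may join those points by chords of the disk in any prescribed pattern. Two chords cross at most once. In particular, (iii) accounts for any crossings made when the passes are continued across the hubs.

\begin{lemma}
\label{cost}
Choose two passes independently, each with $r$ uniform and with $\omega$ independent of $r$ and of law $P$. Their expected cost is at most $\big((K+1)\iota+4\big)/R$.
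\end{lemma}

\begin{proof}
Given the two walks, the indices of the two passes at any prescribed stages are independent and uniform, and so agree with probability $1/R$. Thus each of the $K$ layers of copies of $Y$ contributes $2X_0/(Rm_0^2)$, the $t$th layer of tubes contributes $\sum_{v\in U_t}\deg(v)^2/(Rm_0^2)$, and the hubs contribute $4/R$.
\end{proof}

Below we draw on disjoint unions of closed surfaces whose genera sum to at most $g$. Taking connected sums and adding handles, away from the drawing, then gives a drawing on $S_g$.

\section{A family of curve systems with few crossings}
\label{curves section}

We are now able to determine $\Cr(g,m)$.

\begin{proof}[Proof of Theorem \ref{MainThm}]
The lower bound is Theorem \ref{LowerThm} with $n=0$.

For the upper bound, let $L=\log(m/g)$ and $K=\lceil(1+\epsilon)L/\log\delta\rceil$. By hypothesis, $K\to\infty$ and $K=o(g)$. Consider the network with $R=1$. Each walk determines a pass, which closes up across the hub to a simple closed curve. This curve meets the core of each tube it uses exactly once, and misses the other tubes. Hence distinct walks give curves with distinct non-zero classes in homology modulo $2$, and these form a curve system.

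With $\gamma$ as in \eqref{genus}, take $b=\lfloor g/\gamma\rfloor$ copies of the network, and note that $b\sim g/\gamma$. It suffices to find $M=\lceil m/b\rceil$ curves on each copy. We have $M\sim m/b$ and $M=O(Le^L)=o(\delta^K)$.

Sample $M'=\lceil(1+\epsilon)M\rceil$ walks independently from $P$. By \eqref{small atoms}, the expected number of equal pairs is $o(M)$. So with probability tending to $1$ there are at least $M$ distinct walks. By Lemma \ref{cost} and Markov's inequality, with probability at least $\epsilon/(1+\epsilon)$ the total cost of all pairs is at most
$$(1+\epsilon)\binom{M'}2\big((K+1)\iota+4\big).$$
Thus for large $L$ there are $M$ distinct curves on the network with at most $(1+O(\epsilon))M^2K\iota/2$ crossings. Using them on each of the $b$ copies, and applying Proposition \ref{block}, we find
\begin{align*}
\Cr(g,m)&\le(1+O(\epsilon))\frac{m^2K\iota}{2b}\le(1+O(\epsilon))\frac{m^2K^2h\iota}{2g}\\
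&\le(1+O(\epsilon))\frac{m^2(K\log\delta)^2}{4\pi^2g}\le(1+O(\epsilon))\frac{m^2L^2}{4\pi^2g}.
\end{align*}
As $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of the Corollary]
A system of $m$ curves with average intersection number at most $k$ has a realization with $X\le km^2/2$. If $s=m/(4g)\ge3$, Theorem \ref{LowerThm} gives $\log s-\log\log s-C\le\pi\sqrt{2gk}$, which is the upper bound. Conversely, let $m=\lfloor g\exp((1-\epsilon)\pi\sqrt{2gk})\rfloor$. The hypotheses of Theorem \ref{MainThm} hold, so $\Cr(g,m)\sim(1-\epsilon)^2km^2/2$. This is eventually less than $k\binom m2$.
\end{proof}

\section{Drawing dense graphs}
\label{graphs section}

To draw a given graph we must be able to join any two prescribed hubs. A \emph{route} is either a single pass, or two passes with the second starting on the hub where the first ends. The cost of two routes is the sum of the costs of pairs of passes, one from each. The next lemma combines the leftover hash argument of \cite{ill} with the two-step routing of \cite{valiant}.

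\begin{lemma}
\label{routing}
Given $R$, let $K$ be the least integer with $\delta^K\ge R/\epsilon^3$. There is a network with parameters $K$ and $R$, and for each $r,r'\in\Z/R\Z$ a random route from $Z_r$ to $Z_{r'}$, with the following property. Two independent routes, each with $(r,r')$ uniform, have expected cost at most
$$(1+O(\epsilon))\,\frac{(K+1)\iota+4}{R}.$$
\end{lemma}

\begin{proof}
Choose the values $a_t(v)$ independently and uniformly. For distinct walks $\omega$ and $\omega'$ we then have $a(\omega)=a(\omega')$ with probability $1/R$. Let $p_x$ be the $P$-measure of the set of walks with $a(\omega)=x$. By \eqref{small atoms}, the expected value of $\sum_xp_x^2$ is at most $1/R+\delta^{-K}$. We may therefore fix the $a_t$ so that
$$\sum_x\Big(p_x-\frac1R\Big)^2\le\frac{\epsilon^3}R.$$
Call $x$ \emph{good} if $p_x\ge(1-\epsilon)/R$. All but at most $\epsilon R$ elements are good.

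If $x=r'-r$ is good, use one pass from $Z_r$, whose walk has law $P$ conditioned on $a(\omega)=x$. Otherwise, choose uniformly one of the at least $R/2$ ways to write $x=x_1+x_2$ with both terms good, and use one such pass for $x_1$ followed by one for $x_2$.

Now let $(r,r')$ be uniform. The starting hub of each pass is then uniform and independent of its walk. The expected number of passes with $a(\omega)$ equal to a given good element is at most $1/R+2\cdot\epsilon\cdot2/R$. So the expected number of times that a given pass $(r_0,\omega)$ is used is at most
$$\frac{1+4\epsilon}{1-\epsilon}\cdot\frac{P(\omega)}R.$$
The conclusion follows from Lemma \ref{cost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GraphThm}]
Note that $g$ and $n$ are both at least $\lambda$, and so tend to infinity.

For the lower bound, take a drawing of $G$ with $X=\crs_g(G)$ crossings. Each crossing involves four distinct vertices. Let $n'=\min\{n,\lfloor\epsilon g\rfloor\}$, and restrict the drawing to a uniformly chosen set of $n'$ vertices. The numbers $m'$ of edges and $X'$ of crossings that remain satisfy
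$$\E m'=(1-o(1))(n'/n)^2m\quad\text{and}\quad\E X'\le(n'/n)^4X.$$
Let $m_1=g\lambda/\log\lambda$. Since $(n')^2/g\ge\epsilon^2\lambda/2$ and $m\ge\rho n^2$, we have $m_1=o(\E m')$. Theorem \ref{LowerThm} shows that
$$\sqrt{X'}\ge(1-o(1))\,\frac{(m'-m_1)\log\lambda}{\pi\sqrt{(4+3\epsilon)g}}$$
whenever $m'\ge m_1$, with a uniform error term, and the inequality is trivial otherwise. Taking expectations and using $\sqrt{\E X'}\ge\E\sqrt{X'}$, we obtain
$$X\ge(1-o(1))\,\frac{m^2\log^2\lambda}{\pi^2(4+3\epsilon)g}.$$

For the upper bound, let
$$b=\left\lceil\frac g{n\sqrt{\log\lambda}}\right\rceil,\quad\text{so that}\quad(b-1)n=o(g)\quad\text{and}\quad\frac\lambda4\le\frac g{b^2}\le\lambda\log\lambda.$$
Indeed, if $b=1$ then $g^2\le n^2\log\lambda$, while if $b\ge2$ then $\lambda=n^2/g$ and rounding up changes $b$ by a factor of at most $2$. Regard $K$ and $\gamma$ as functions of $R$, by Lemma \ref{routing} and \eqref{genus}. Then $\gamma(R)$ is of order $R\log R$, and $\gamma(R+1)/\gamma(R)\to1$. Let $R$ be the largest integer with $b^2\gamma(R)\le g-2(b-1)n$. It follows that
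\begin{equation}
\label{parameters}
b^2\gamma\sim g,\qquad K\log\delta\sim\log\lambda,\qquad bR=O\Big(\frac g{b\log\lambda}\Big)=o(n).
\end{equation}

Take $b^2$ copies $\mathcal N_{ij}$, $1\le i,j\le b$, of the network of Lemma \ref{routing}. Give each vertex $x$ of $G$ an independent uniform label $(i_x,r_x)\in\{1,\ldots,b\}\times\Z/R\Z$. Place $x$ on a sphere of its own, and join this sphere by a tube to the hub $Z_{r_x}$ of each of the $2b-1$ networks $\mathcal N_{ij}$ with $i_x\in\{i,j\}$. The first of these tubes adds no genus, so the total genus is at most $b^2\gamma+2(b-1)n\le g$.

Orient the edges of $G$ arbitrarily. Draw the edge from $x$ to $y$ along an independent random route from $Z_{r_x}$ to $Z_{r_y}$ in $\mathcal N_{i_xi_y}$, continued across the hubs to the spheres of $x$ and $y$. The sphere of $x$ together with its tubes is a planar surface, on which all the edges can be joined to $x$ without crossing.

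Two edges with a common vertex use the same network with probability at most $1/b$, and then cross $O(K)$ times. By \eqref{parameters}, such pairs contribute an expected
$$O(n^3K/b)=o\big(m^2K/(b^2R)\big)$$
crossings. Two edges without a common vertex use the same network with probability $1/b^2$, and their routes are then distributed as in Lemma \ref{routing}. After self-crossings are removed, some outcome therefore shows that, for large $\lambda$,
$$\crs_g(G)\le(1+O(\epsilon))\frac{m^2K\iota}{2b^2R}\le(1+O(\epsilon))\frac{m^2K^2h\iota}{2g}\le(1+O(\epsilon))\frac{m^2\log^2\lambda}{4\pi^2g},$$
where we have used \eqref{parameters} and Proposition \ref{block}. Letting $\epsilon\to0$ in the two bounds completes the proof.
\end{proof}

\end{document}
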